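\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\VB}{\mathrm{VB}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}
\begin{center}
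Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent
{\Large\bfseries\raggedright On the exponential decay of spin correlations in two-dimensional nearest-neighbor valence-bond states\par}

\begin{quotation}
\small\noindent
We prove that spin correlations decay exponentially in the $S=1/2$
nearest-neighbor resonating valence bond (RVB) states on the square,
kagome, and honeycomb lattices. The bound holds, with the same
constants, for every superposition of nearest-neighbor singlet
coverings. No positivity, symmetry, or locality is required of the
amplitudes, and every local observable without a spin-singlet component
is covered. The proof writes the quantum expectation exactly as an
average over a positive measure of $\SU$ gauge fields. Commutators of
local rotations then show that the spin stiffness of this measure
vanishes, and a percolation argument gives exponential decay.
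The one lattice-specific input is the local linear independence of
valence-bond states, established by Seidel and by Wildeboer and Seidel.
The method also applies to all injective $\SU$-symmetric projected
entangled pair states. We do not obtain a useful numerical bound on the
correlation length, and we do not treat the triangular lattice.
\end{quotation}

{\small\tableofcontents}

\section{Introduction}

The resonating valence bond state was proposed by Anderson as a state of
a quantum antiferromagnet without magnetic order
\cite{Anderson73,Anderson87}. Its simplest version is the sum of all
coverings of the lattice by nearest-neighbor singlets
\cite{KRS,Sutherland}. The span of these coverings is the space on which
quantum dimer models are built \cite{RK}, and it contains exact ground
states of several local $\SU$-invariant Hamiltonians
\cite{CCK,Seidel,CanoFendley}.

This picture rests on the expectation that short valence bonds produce
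only short-ranged spin correlations. The statement is obvious for a
single covering. It is not obvious for a superposition, because
different coverings are not orthogonal, and two coverings that differ
along a long loop correlate all the spins on that loop. In three
dimensions the expectation appears to be false: simulations find
antiferromagnetic long-range order in nearest-neighbor RVB states
\cite{AAM}.

For the square lattice, exponential decay was observed in 1988 in the
Monte Carlo study of Liang, Dou\c{c}ot, and Anderson \cite{LDA}; see
also \cite{KohmotoShapir}. Later simulations support it on both the
square \cite{AlbuquerqueAlet,TSH} and kagome \cite{WS12,YangYao}
lattices. To our knowledge it has not been proved for either lattice.
There is no small parameter. On the square lattice, moreover, the
simulations show that correlations of singlet observables decay only as
a power, so a proof cannot be expected to proceed by showing that all
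correlations are short-ranged.

In this paper we prove exponential decay for these states, and in fact
for every vector in the span of the coverings. Short-ranged spin
correlations are thus a property of the valence-bond space itself.

\medskip
The key observation is that the norm of a valence-bond state contains a
small amount of hidden gauge noise. Rotate one spin of every valence bond
by an independent random matrix close to the identity. On average, this
reduces the overlap of two coverings by a fixed factor for each edge on
which they differ. If we divide by these factors beforehand, the average
is exactly the original overlap. The division could destroy positivity.
We show that it does not, provided that the presence of a bond can be
detected by a local operator. Such operators were constructed by Seidel
\cite{Seidel} and by Wildeboer and Seidel \cite{WS11}, who extended the
linear independence theorem of Chayes, Chayes, and Kivelson \cite{CCK}.
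The result is a probability measure on gauge fields. The amplitudes of
the state enter it only through a gauge-invariant factor, which is not
affected by local spin rotations.

\medskip
The closest precedent for the rest of the proof is the recent solution of
Polyakov's conjecture \cite{Polyakov} on the classical $O(N)$ ferromagnet
in two dimensions. Exponential decay at all temperatures for $N\ge3$ was
proved by OpenAI \cite{OpenAI} using spin waves, by Ding, Huang, and Yang
\cite{DHY} using loop soups, and in \cite{NLSM,Li} using the spin
stiffness. For related classical models see \cite{Oshikawa,Pei}.
The theorems for ferromagnets do not apply to our measure, which on each
gauge orbit is a frustrated model with hard constraints. We therefore
prove the estimate that we need directly, without correlation
inequalities.

\section{Definitions and main results}

\subsection{Valence-bond states and local independence}

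Let $\cL$ be a $\Z^2$-periodic graph with finitely many sites and edges
per unit cell. We choose the unit cell so that the endpoints of each edge
lie in cells at sup-distance at most one. Let $\cL_L=\cL/L\Z^2$. The
distance between sets of sites is measured by the sup-distance of their
unit cells on the torus. Each site $i$ carries a spin
$\boldsymbol S_i$ with $S=1/2$.

Fix an orientation of each edge $e$, and let
$s_e=(|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle)/\sqrt2$
be the singlet on its endpoints. For a matching $D$, that is, a set of
disjoint edges, put $s_D=\bigotimes_{e\in D}s_e$. A dimer covering is a
matching that covers every site. The valence-bond space is
\begin{equation}
\VB_L=\operatorname{span}\{s_D: D\text{ is a dimer covering of }\cL_L\}.
\end{equation}

\begin{definition}\label{D:LI}
The lattice $\cL$ is \emph{locally independent} if the following holds
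for every edge $e$. There are a finite set of sites $\cC_e$, containing
the endpoints of $e$, and an operator $N_e$ supported in $\cC_e$, such
that
\begin{equation}\label{e:LI}
N_e(s_D\otimes\phi)=\mathbf 1\{e\in D\}\,s_D\otimes\phi
\end{equation}
for every finite matching $D$ that covers $\cC_e$ and every vector $\phi$
of any finite set of spins not covered by $D$.
\end{definition}

The operator $N_e$ need not be self-adjoint. We take $\cC_e$ and $N_e$
periodic, and then \eqref{e:LI} holds on all sufficiently large tori.
The square, kagome, and honeycomb lattices are locally independent
\cite{Seidel,WS11}. Appendix~\ref{S:appendix} states these results
precisely.

\subsection{The main theorem and its consequences}

Let $U_g$ denote the uniform spin rotation by $g\in\SU$. We call an
operator $O$ \emph{non-singlet} if $\int U_g^*OU_g\,dg=0$. Examples are
the components of $\boldsymbol S_i$, of the vector chirality
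$\boldsymbol S_i\times\boldsymbol S_j$, and of the spin-nematic tensor.

\begin{theorem}[Exponential decay in the valence-bond space]\label{T:main}
Let $\cL$ be locally independent and let $d\ge1$. There are constants
$C,\xi>0$, depending only on $\cL$ and $d$, with the following property.
Let $O$ and $O'$ be operators supported in blocks $I$ and $I'$ of
$d\times d$ unit cells, and suppose that $O$ is non-singlet. Then
\begin{equation}\label{e:main}
|\ip{\Psi}{OO'\Psi}|
\le C\,\norm O\,\norm{O'}\,e^{-\dist(I,I')/\xi}\,\norm\Psi^2
\end{equation}
for every $L$ and every $\Psi\in\VB_L$.
\end{theorem}

\begin{corollary}[Spin correlations of RVB states]\label{C:RVB}
On the square, kagome, and honeycomb lattices, there are $C,\xi>0$ such
that every nonzero state $\Psi=\sum_Dc_Ds_D\in\VB_L$ satisfies
\begin{equation}
\frac{|\ip{\Psi}{\boldsymbol S_i\cdot\boldsymbol S_j\,\Psi}|}{\norm\Psi^2}
\le Ce^{-\dist(i,j)/\xi}
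\end{equation}
for all sites $i,j$ and all $L$.
\end{corollary}

This includes the equal-amplitude RVB states, with any choice of signs
and in any topological sector. It also applies to a planar region with
open boundary whose complement in a large torus has a dimer covering,
since we may tensor the state with that covering.

On a bipartite lattice, orient all singlets from one sublattice to the
other. For the equal-amplitude state, the correlation of two distinct
spins is then $\pm3/4$ times the probability that they lie on the same
loop of Sutherland's loop gas \cite{Sutherland}. Hence the diameter of
the loop through a given site has an exponential tail.

Our second theorem concerns projected entangled pair states (PEPS) on
the square torus $(\Z/L\Z)^2$. Each edge $e$ carries a unitary
representation $\rho_e$ of $\SU$ on a space $V_e$. Let
$\omega_e\in V_e\otimes\overline{V_e}$ be the canonical maximally
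entangled vector, with the factor $V_e$ at the tail of $e$ and the other
factor at its head. At each site $z$, let $T_z$ be an intertwiner from
the four adjacent factors to a finite-dimensional unitary representation
$\mathcal H_z$. Put $\Psi=(\bigotimes_zT_z)(\bigotimes_e\omega_e)$.

\begin{theorem}[Injective symmetric PEPS]\label{T:PEPS}
Suppose that $\dim V_e\le d_0$ for every $e$ and
$\kappa_0^{-1}\le T_z^*T_z\le1$ for every $z$. There are $C,\xi>0$,
depending only on $d_0$ and $\kappa_0$, such that \eqref{e:main} holds
with $I=\{x\}$ and $I'=\{y\}$, for every non-singlet $O$ on
$\mathcal H_x$ and every $O'$ on $\mathcal H_y$.
\end{theorem}

No translation invariance and no gap of a parent Hamiltonian is assumed.

\subsection{Organization and relation to earlier arguments}

Section~\ref{S:gauge} constructs the gauge-field measure and deduces
Theorem~\ref{T:main} from a decay estimate for such measures,
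Proposition~\ref{P:decay}. Section~\ref{S:twist} shows that a slowly
varying rotation costs almost nothing after short scales have been
averaged out. Section~\ref{S:percolation} uses this to prove
Proposition~\ref{P:decay}. Section~\ref{S:PEPS} proves
Theorem~\ref{T:PEPS}.

\medskip\noindent
\emph{What is taken from earlier work.}
The operators $N_e$ come from \cite{Seidel,WS11}. The general plan of
Sections~\ref{S:twist} and \ref{S:percolation} is shared with the work on
the $O(N)$ ferromagnet, and is explicit in \cite{Li}: a stiffness is
monotone under subdivision, non-abelian symmetry forces its limit to
vanish, and a finite-size argument gives exponential decay. We claim no
priority for this plan or for the use of non-commuting spin waves.
The coupling in Section~\ref{S:coupling} is that of van den Berg and Maes
\cite{vdBM}, and the induction in Lemma~\ref{L:positive} is patterned on
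the proof of the Lov\'asz local lemma. The main new step is the positive
representation of Section~\ref{S:gauge}.

\section{Valence-bond states and their gauge-field representation}
\label{S:gauge}

\subsection{Admissible measures}

Let $\T=\Z/L_1\Z\times\Z/L_2\Z$, with sup-distance $|x-y|$. Let $E$ be a
finite set of oriented edges, possibly multiple. Each $e\in E$ has a tail
$e_-\in\T$ and a head $e_+\in\T$ with $|e_+-e_-|=1$, and at most $\Delta$
edges meet each point. A gauge field is an element $A\in\SU^E$, and $dA$
is the normalized Haar measure. A gauge transformation $g:\T\to\SU$ acts
by
\begin{equation}
(g\cdot A)_e=g(e_-)A_e\,g(e_+)^{-1}.
\end{equation}
We write $\gamma_x$ for the transformation equal to $\gamma$ at $x$ and
to $1$ elsewhere.

Fix a function $w=\varphi^4$ on $\SU$ with $\int w=1$, where
$\varphi\ge0$ is a smooth class function. Put $P(A)=\prod_{e\in E}w(A_e)$.
We call a probability measure
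\begin{equation}\label{e:mu}
\mu(dA)=P(A)\,m(A)\,dA
\end{equation}
\emph{admissible with constant $\kappa$} if $m\ge0$ is continuous and
gauge invariant, and if the conditional density of each $A_e$, given all
the other edges, is at most $\kappa\,w(A_e)$. No locality is required of
$m$.

\begin{proposition}[Decay for admissible measures]\label{P:decay}
Let $\Gamma$ be a finite subgroup of $\SU$ and $\chi$ a nontrivial
one-dimensional character of $\Gamma$. There is an integer $\ell$,
depending only on $\Delta,w,\kappa,\Gamma$, such that the following holds
when $L_1,L_2\ge20\ell$. Let $\mu$ be admissible with constant $\kappa$,
let $x\ne y$, and let $F$ be a measurable function with $|F|\le1$ almost
surely. Suppose that $F$ is invariant under all gauge transformations
with $g(x)=g(y)=1$, and that $F(\gamma_x\cdot A)=\chi(\gamma)F(A)$ for
$\gamma\in\Gamma$. Then
\begin{equation}\label{e:decay}
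|\mu(F)|\le4\cdot2^{-|x-y|/(2\ell)}.
\end{equation}
\end{proposition}

In the rest of this section we deduce Theorem~\ref{T:main} from this
proposition.

\subsection{Twisted valence bonds}\label{S:twisted}

We begin with two reductions. Consider the operators on the block $I$
that have a definite nonzero charge under rotations about some axis.
They are non-singlet. Their span is rotation invariant and contains the
highest-weight vector of each nontrivial irreducible component, so it is
the whole space of non-singlet operators. This space is finite
dimensional, and we may therefore assume that $O$ belongs to a fixed
basis of such operators. Then there are a finite cyclic group $\Gamma$
and a nontrivial character $\chi$ with
\begin{equation}\label{e:charge}
U_\gamma^*OU_\gamma=\chi(\gamma)O,\qquad\gamma\in\Gamma.
\end{equation}

Next, in each coordinate circle of the torus of unit cells, contract the
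two intervals onto which $I$ and $I'$ project. This gives a map $\pi$ from
the sites of $\cL_L$ to a torus $\T$ with $L_1,L_2\ge L-2d$. It sends $I$
and $I'$ to points $x$ and $y$ with $|x-y|\ge\dist(I,I')-2d$. Let $E$ be
the set of edges of $\cL_L$ whose endpoints have different images,
regarded as edges on $\T$. The degree bound $\Delta$ depends only on
$\cL$ and $d$. Since \eqref{e:main} is trivial at bounded distance, we
may assume that $L$ is large and that $|x-y|\ge2$.

For $e\in E$, let $A_e$ act on the spin at the tail of $e$. For a dimer
covering $D$ put
\begin{equation}
s_D(A)=\Bigl(\prod_{e\in D\cap E}A_e\Bigr)s_D.
\end{equation}
Every $a\in\SU$ satisfies $(1\otimes a)s_e=(a^{-1}\otimes1)s_e$. Hence
\begin{equation}\label{e:covariance}
s_D(g\cdot A)=\Bigl(\bigotimes_i g(\pi(i))\Bigr)s_D(A).
\end{equation}

Choose $w$ supported in $\{a:\norm{a-1}\le\eta\}$, where $\eta$ is fixed
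in \eqref{e:eta} below. By Schur's lemma,
$\int w(a)\,a\,da=\lambda\,1$ with $1-\eta\le\lambda\le1$. Let
$\Psi=\sum_Dc_Ds_D$ be normalized. For an operator $M$ define
\begin{equation}\label{e:QA}
Q_A(M)=\sum_{D,D'}\overline{c_D}\,c_{D'}\,
\lambda^{-|(D\triangle D')\cap E|}\,\ip{s_D(A)}{Ms_{D'}(A)}.
\end{equation}

\begin{lemma}[The exact average]\label{L:average}
If the support of $M$ contains at most one endpoint of each $e\in E$,
then $\int P(A)\,Q_A(M)\,dA=\ip\Psi{M\Psi}$.
\end{lemma}
\begin{proof}
Consider one matrix element in \eqref{e:QA} and an edge $e\in E$.
If $e\in D\cap D'$, move the rotation to an endpoint of $e$ outside the
support of $M$. It then cancels between the two vectors, so the matrix
element does not depend on $A_e$. If $e\in D\triangle D'$, the matrix
element is linear or antilinear in $A_e$, and integration replaces $A_e$
by $\lambda1$. These factors cancel the power of $\lambda$ in
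\eqref{e:QA}.
\end{proof}

\subsection{Positivity of the twisted norm}

We now show that $Q_A(1)>0$ when all $A_e$ are close to $1$. The edges
are twisted one at a time.

Let $B_e$ consist of the sites of $\cC_e$ and their neighbors. Choose
constants $K,b\ge1$, depending only on $\cL$, such that
$\norm{N_e},\norm{1-N_e}\le K$ and each $B_e$ meets at most $b$ of the
sets $B_{e'}$. Set
\begin{equation}\label{e:eta}
\eta=\bigl(24\cdot16^bK^2\bigr)^{-1},
\end{equation}
and fix $A$ with $\norm{A_e-1}\le\eta$ for all $e\in E$.

For $S\subset E$, let $\cV_S$ be the span of the vectors $s_D\otimes\phi$
on $\cL_L$ in which the matching $D$ covers $\bigcup_{e\in S}\cC_e$.
These spaces decrease as $S$ grows, and all contain $\VB_L$. By
\eqref{e:LI}, the operators $N_e$ with $e\in S$ act on $\cV_S$ as
commuting idempotents. For $p\subset S$, put
\[
N_p=\prod_{e\in p}N_e\prod_{e\in S\setminus p}(1-N_e),
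\qquad A_p=\prod_{e\in p}A_e.
\]
The operator $N_p$ vanishes on $\cV_S$ unless $p$ is a matching, so the
order of the factors in $A_p$ will not matter. For
$\psi,\psi'\in\cV_S$ define
\begin{equation}\label{e:QS}
Q_S(\psi,M,\psi')=\sum_{p,p'\subset S}\lambda^{-|p\triangle p'|}
\ip{A_pN_p\psi}{MA_{p'}N_{p'}\psi'},
\end{equation}
and put $|\psi|_S^2=Q_S(\psi,1,\psi)$. Then
$|\psi|_\varnothing=\norm\psi$ and $Q_E(\Psi,M,\Psi)=Q_A(M)$. For a set
of sites $J$, let $n_S(J)$ be the number of $e\in S$ with
$B_e\cap J\ne\varnothing$.

\begin{lemma}[Positivity and local bounds]\label{L:positive}
For every $S\subset E$ and $\psi,\psi'\in\cV_S$, we have
$|\psi|_S^2\ge0$ and
\begin{equation}\label{e:half}
\tfrac12|\psi|_{S\setminus e}^2\le|\psi|_S^2\le2|\psi|_{S\setminus e}^2
\qquad(e\in S).
\end{equation}
For every operator $M$ supported in $J$,
\begin{equation}\label{e:localbound}
|Q_S(\psi,M,\psi')|\le4^{n_S(J)}\norm M\,|\psi|_S\,|\psi'|_S.
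\end{equation}
\end{lemma}

\begin{proof}
We first record a consequence of the nonnegativity of $|\cdot|_S^2$.
Suppose that $M$ is supported in $J$ and that $n_S(J)=0$. Then $M$
preserves $\cV_S$, because in a spanning vector we may absorb into $\phi$
all the dimers that do not touch $\bigcup_{e\in S}\cC_e$. It also
commutes with every $N_p$ and $A_p$. The same is true of
$M'=(\norm M^2-M^*M)^{1/2}$, and \eqref{e:QS} gives
$|M\psi|_S^2+|M'\psi|_S^2=\norm M^2|\psi|_S^2$. Therefore
\begin{equation}\label{e:far}
|M\psi|_S\le\norm M\,|\psi|_S\qquad\text{if }n_S(J)=0.
\end{equation}
Since $Q_S(\psi,M,\psi')=Q_S(\psi,1,M\psi')$ in this case, the
Cauchy--Schwarz inequality gives \eqref{e:localbound} when $n_S(J)=0$.

We now use induction on $|S|$. The case $S=\varnothing$ is trivial.
Suppose that the lemma holds for all proper subsets of $S$. Take
$e\in S$ and put $S'=S\setminus e$. Let $S''$ consist of the $e'\in S'$
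with $B_{e'}\cap B_e=\varnothing$, so that $|S'\setminus S''|\le b$.

Write $\psi_1=N_e\psi$ and $\psi_0=\psi-\psi_1$, and similarly for
$\psi'$. These vectors lie in $\cV_S$. Apply \eqref{e:half} at most $b$
times, then \eqref{e:far} for $S''$, and then \eqref{e:half} again. This
gives
\begin{equation}\label{e:components}
|\psi_i|_{S'}\le2^{b/2}|\psi_i|_{S''}\le2^{b/2}K|\psi|_{S''}
\le2^bK|\psi|_{S'},\qquad i=0,1.
\end{equation}
Separating the edge $e$ in \eqref{e:QS}, we find
\[
Q_S(\psi,M,\psi')-Q_{S'}(\psi,M,\psi')
=\sum_{i,j\in\{0,1\}}Q_{S'}(\psi_i,M_{ij},\psi'_j),
\]
where $M_{ij}=\lambda^{-|i-j|}(A_e^*)^iMA_e^{\,j}-M$. We have
$\norm{M_{ij}}\le3\eta\norm M$. The support of $M_{ij}$ lies in $J$
together with one site of $B_e$, which increases $n_{S'}$ by at most $b$.
Thus \eqref{e:localbound} for $S'$, \eqref{e:components}, and
\eqref{e:eta} give
\begin{equation}\label{e:difference}
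|Q_S(\psi,M,\psi')-Q_{S'}(\psi,M,\psi')|
\le\tfrac12\,4^{n_{S'}(J)}\norm M\,|\psi|_{S'}|\psi'|_{S'}.
\end{equation}

Taking $M=1$ and $J=\varnothing$ proves \eqref{e:half}, and hence
nonnegativity for $S$. It remains to prove \eqref{e:localbound} when
$n=n_S(J)\ge1$. Choose $e$ with $B_e\cap J\ne\varnothing$, so that
$n_{S'}(J)=n-1$. By \eqref{e:difference}, the induction hypothesis, and
\eqref{e:half},
\[
|Q_S(\psi,M,\psi')|
\le\tfrac32\,4^{n-1}\norm M\,|\psi|_{S'}|\psi'|_{S'}
\le3\cdot4^{n-1}\norm M\,|\psi|_S|\psi'|_S.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem from the decay estimate}

Put $m(A)=\max\{Q_A(1),0\}$. This function is continuous, and it is gauge
invariant by \eqref{e:covariance}. By Lemma~\ref{L:positive},
$m(A)=Q_A(1)>0$ on the support of $P$. Lemma~\ref{L:average} then shows
that \eqref{e:mu} is a probability measure. On the support of $P$,
\eqref{e:half} places $m(A)$ within a factor two of
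$|\Psi|_{E\setminus e}^2$, which does not depend on $A_e$. Hence $\mu$ is
admissible with $\kappa=4$.

Define $F(A)=Q_A(OO')/Q_A(1)$ where $m(A)>0$, and $F(A)=0$ elsewhere.
Since $|x-y|\ge2$, Lemma~\ref{L:average} gives
\begin{equation}
\ip\Psi{OO'\Psi}=\mu(F).
\end{equation}
By \eqref{e:localbound}, $|F|\le4^{n_E(I\cup I')}\norm O\norm{O'}$ almost
surely, and the exponent is bounded in terms of $\cL$ and $d$. By
\eqref{e:charge} and \eqref{e:covariance}, $F$ has the transformation
properties required in Proposition~\ref{P:decay}. That proposition gives
\eqref{e:main}. \hfill$\Box$

\medskip
The constants $\Delta,w,\kappa$ do not depend on the amplitudes $c_D$,
which explains the uniformity in Theorem~\ref{T:main}. The next two
sections concern only admissible measures.

\section{The cost of a slowly varying rotation}\label{S:twist}

\subsection{Grids and averaged weights}

A \emph{grid of mesh $r$} is obtained by cutting each coordinate circle of
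$\T$ into arcs with lengths in $[r,2r]$. Its \emph{cells} are the closed
rectangles formed by pairs of arcs, and its \emph{skeleton} is the union
of their boundaries. A grid of mesh $r'$ can be refined to one of any
integer mesh $r\le r'$.

Assign each edge to one cell containing both its endpoints. Let $P_c$ be
the product of $w(A_e)$ over the edges assigned to $c$, and put
\begin{equation}
Z_c(A)=\int P_c(g\cdot A)\,dg,
\end{equation}
where $g$ runs over the gauge transformations supported in the interior
of $c$. Such transformations affect only edges assigned to $c$. They
form a normal subgroup of the gauge group, so this average commutes with
every gauge transformation. In particular, since $w$ is a class function,
$Z_c$ is invariant under constant gauge transformations.

Fix a grid of mesh $\ell$. Let $\Lambda$ be a block of $6\times6$ cells,
and let $\Lambda'$ be its central block of $4\times4$ cells. A real
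function $f$ on $\T$ is \emph{slow} if it vanishes outside the interior of
$\Lambda'$ and $|f(z)-f(z')|\le|z-z'|/\ell$. Let $\tau_a=i\sigma_a/2$,
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. An
$\su$-valued function is slow if its three components in this basis are
slow. For a gauge transformation $g$ put
\begin{equation}
\mathcal R_g(A)=\prod_{c\subset\Lambda'}\frac{Z_c(g\cdot A)}{Z_c(A)}.
\end{equation}
The denominators are positive $\mu$-almost surely.

\begin{proposition}[A small cost]\label{P:twist}
For every $\varepsilon>0$ there is an $\ell$, depending only on
$\varepsilon,\Delta,w,\kappa$, such that the following holds for every
grid of mesh $\ell$ and every block $\Lambda$. Let $\mu$ be admissible,
and let $\nu=\mu(\,\cdot\,|\,\cB)$, where $\cB$ is an event of positive
probability determined by the edges with no endpoint in $\Lambda$. If
$g=e^{f_1}\cdots e^{f_k}$ with slow $\su$-valued $f_1,\ldots,f_k$, then
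\begin{equation}\label{e:twist}
\nu\bigl((\sqrt{\mathcal R_g}-1)^2\bigr)\le9k^2\varepsilon.
\end{equation}
\end{proposition}

In this section $C$ denotes constants depending only on
$\Delta,w,\kappa$, and $C_r$ may also depend on $r$.

\subsection{Reduction to a stiffness}

Write $\nu=P\,\fm$. The finite measure $\fm$ is invariant under gauge
transformations supported in $\Lambda$. Let $\cG$ be the given grid or a
refinement of it. Consider the group of gauge transformations supported
in $\Lambda$ and trivial on the skeleton of $\cG$. Let $\cF_\cG$ be its
invariant $\sigma$-field, and let $P_\cG$ be the average of $P$ over it.
Thus $P_\cG$ is obtained from $P$ by replacing $P_c$ with $Z_c$ for each
$c\subset\Lambda$. We have $\nu(F)=\int FP_\cG\,d\fm$ for
$\cF_\cG$-measurable $F$. For the grid of mesh $\ell$, it follows that
\begin{equation}\label{e:hellinger}
\nu\bigl((\sqrt{\mathcal R_g}-1)^2\bigr)
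\le\bigl\Vert\sqrt{P_\cG}\circ g-\sqrt{P_\cG}\bigr\Vert_{L^2(\fm)}^2.
\end{equation}
We shall bound the right side.

\medskip\noindent
\emph{Removing the zeros of $w$.}
Let $|\nabla^kw|$ be the largest absolute derivative of $w$ along $k$
left- or right-invariant unit vector fields. Put
\[
\Xi_e=\max_{k=1,2,3}\bigl(|\nabla^kw(A_e)|/w(A_e)\bigr)^{1/k}.
\]
Replace $w$ by $w+\delta$, also in $\Xi_e$, and rescale $\fm$ so that
$P\,\fm$ remains a probability measure. The right side of
\eqref{e:hellinger} converges to its original value as
$\delta\downarrow0$. Since $|\nabla^kw|\le C\varphi^{4-k}$, we have
$(w+\delta)\,\Xi_e^4\le C\,\mathbf 1\{w>0\}$. For an edge meeting
$\Lambda$, the upper limit of the fourth moment of $\Xi_e$ is therefore at
most $C\nu(1/w(A_e))\le C\kappa$. So we may assume from now on that $w$ is
smooth and strictly positive, and that
\begin{equation}\label{e:moment}
\nu(\Xi_e^4)\le C\qquad\text{for every edge $e$ meeting }\Lambda.
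\end{equation}
No other quantitative property of $w$ will be used.

\medskip\noindent
\emph{Generators.}
For a real function $u$ on $\T$, define
$X_u^aF(A)=\frac d{dt}F(e^{tu\tau_a}\cdot A)\big|_{t=0}$. Write $X^a$
when $u=1$. Generators with the same index $a$ commute, and
\begin{equation}\label{e:commutator}
[X_u^1,X_v^2]=X_{uv}^3,
\end{equation}
together with the cyclic permutations of this relation. If $u$ is
supported in $\Lambda$, then $X_u^a$ is antisymmetric on smooth functions
in $L^2(\fm)$.

We shall prove that, for a suitable $\ell$ and every slow real $f$,
\begin{equation}\label{e:target}
\sum_{a=1}^3\nu\bigl((X_f^a\log P_\cG)^2\bigr)\le3\varepsilon,
\end{equation}
where $\cG$ is the grid of mesh $\ell$. This implies
Proposition~\ref{P:twist}. Indeed, for slow $f=\sum_af^a\tau_a$ it gives
\[
\bigl\Vert\sqrt{P_\cG}\circ e^f-\sqrt{P_\cG}\bigr\Vert_{L^2(\fm)}
\le\Bigl\Vert\sum_aX_{f^a}^a\sqrt{P_\cG}\Bigr\Vert_{L^2(\fm)}
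\le\tfrac32\sqrt{3\varepsilon}\le3\sqrt\varepsilon,
\]
because the transformations $e^{tf}$ preserve $\fm$. The triangle
inequality and \eqref{e:hellinger} then give \eqref{e:twist}.

\medskip\noindent
\emph{Averaging over constant rotations.}
The left sides of \eqref{e:moment} and \eqref{e:target} do not change if
we average $\fm$ over constant gauge transformations. The averaged
measure is still invariant under transformations supported in $\Lambda$.
We may thus assume that $\nu$ is invariant under constant
transformations. In particular,
\begin{equation}\label{e:global}
\nu(X^aF)=0\qquad\text{for smooth }F,
\end{equation}
and the three terms in \eqref{e:target} are equal.

Fix a slow real $f$, and write $\norm\cdot_p$ for the norm of $L^p(\nu)$.
Put
\begin{equation}
\zeta_\cG=X_f^3\log P_\cG=\sum_{c\subset\Lambda'}X_f^3\log Z_c.
\end{equation}
Since averaging commutes with $X_f^3$,
\begin{equation}\label{e:martingale}
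\zeta_\cG=\nu(X_f^3\log P\,|\,\cF_\cG).
\end{equation}
Integration by parts and rotation invariance give
\begin{equation}\label{e:stiffness}
\norm{\zeta_\cG}_2^2=-\sum_{c\subset\Lambda'}\nu(X_f^2X_f^2\log Z_c).
\end{equation}
Here and below, the upper index of a generator always denotes its axis.
The quantity \eqref{e:stiffness} is the stiffness at the scale of $\cG$.
By \eqref{e:martingale} it decreases when the grid becomes coarser. We
must show that it is at most $\varepsilon$ at mesh $\ell$.

\subsection{Two rotations about different axes}

For an integer $R\ge1$, call a real function $u$ an \emph{$R$-bump} if it
is supported in a square of side $6R$ contained in $\Lambda$, is bounded
by $5$, and is $5/R$-Lipschitz.

\begin{lemma}[A scale-independent bound]\label{L:pair}
If $u$ and $v$ are $R$-bumps, then $\norm{(X_u^1X_v^2P)/P}_2\le C$.
Also $\norm{X_f^3\log P}_2\le C$.
\end{lemma}
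\begin{proof}
Let $p$ be one of the functions $u,v,uv,uv^2,f$. In two dimensions each of
them satisfies $\sum_e(p(e_+)-p(e_-))^2\le C$. Put $V=X_p^a$ and
$\theta=V\log P$. A constant may be subtracted from $p$ in each term of
$VV\log P=\sum_eVV\log w(A_e)$. Hence
\[
|V\theta|\le C\sum_e(p(e_+)-p(e_-))^2\,\Xi_e^2,
\]
and $\norm{V\theta}_2\le C$ by \eqref{e:moment}. Integration by parts
gives $\nu(\theta^4)=-3\nu(\theta^2\,V\theta)$, so
$\norm\theta_4^2\le3\norm{V\theta}_2\le C$. This proves the second
assertion. Put $\Omega=\sqrt P$. Then
\[
V\Omega=\tfrac12\theta\,\Omega,\qquad
VV\Omega=(\tfrac12V\theta+\tfrac14\theta^2)\,\Omega,
\]
and both functions have norm at most $C$ in $L^2(\fm)$.

Now set $X=X_u^1$, $Y=X_v^2$, and $W=[X,Y]=X_{uv}^3$, so that
$[W,Y]=-X_{uv^2}^1$. Antisymmetry in $L^2(\fm)$ gives
\begin{align*}
\ip{XY\Omega}{YX\Omega}
&=\ip{YY\Omega}{XX\Omega}+\ip{WY\Omega}{X\Omega}\\
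&=\ip{YY\Omega}{XX\Omega}-\ip{W\Omega}{YX\Omega}
 +\ip{[W,Y]\Omega}{X\Omega}.
\end{align*}
Adding $\ip{XY\Omega}{W\Omega}$ to both sides, we obtain
\[
\norm{XY\Omega}^2=\ip{YY\Omega}{XX\Omega}+\norm{W\Omega}^2
+\ip{[W,Y]\Omega}{X\Omega}\le C.
\]
Finally,
$(XYP)/P=2(XY\Omega)/\Omega+\frac12(X\log P)(Y\log P)$, and the last
product is controlled by the $L^4$ bounds.
\end{proof}

\subsection{Comparing the stiffness at two scales}

\begin{lemma}[A positive stiffness must decrease]\label{L:scales}
Let $\cG'$ be the given grid or a refinement of it, of mesh $r'\le\ell$.
Let $\cG$ be a refinement of $\cG'$ of mesh $r$, where $r'\ge9r^2$. Then
\begin{equation}\label{e:scales}
\norm{\zeta_\cG}_2^2
\le C\bigl(\norm{\zeta_\cG}_2^2-\norm{\zeta_{\cG'}}_2^2\bigr)^{1/2}
+\frac{C_r}{\sqrt{r'}}.
\end{equation}
\end{lemma}

\begin{proof}
We construct a function $T$ of bounded norm that is orthogonal to
$\zeta_{\cG'}$ and whose inner product with $\zeta_\cG$ is close to the
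stiffness.

Put $R=\lfloor\sqrt{r'}\rfloor$, so that $2r\le R$ and $3R\le r'$.
Identify $\Lambda$ with a rectangle in $\Z^2$. Let $\mathcal Q$ be the set
of points of $R\Z^2\cap\Lambda'$ at distance at least $R$ from the
skeleton of $\cG'$. For $q\in\mathcal Q$ define
\[
u_q(z)=\prod_{i=1,2}\Bigl(1-\frac{|z_i-q_i|}R\Bigr)_+,\qquad
v_q(z)=\bigl(f(z)-f(q)\bigr)
\min\Bigl\{1,\Bigl(3-\frac{|z-q|}R\Bigr)_+\Bigr\}.
\]
The sum $\sum_{q\in\mathcal Q}u_q$ takes values in $[0,1]$. It equals one
at every point of $\Lambda'$ at distance at least $2R$ from the skeleton
of $\cG'$. Set
\[
T_q=\frac{X_{u_q}^1X_{v_q}^2P}P,\qquad T=\sum_{q\in\mathcal Q}T_q.
\]
Two integrations by parts give, for smooth $F$,
\begin{equation}\label{e:parts}
\nu(T_qF)=\nu(X_{v_q}^2X_{u_q}^1F).
\end{equation}

The functions $u_q$ and $(\ell/R)v_q$ are $R$-bumps, so
$\norm{T_q}_2\le CR/\ell$ by Lemma~\ref{L:pair}. The function $T_{q'}$
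depends only on edges meeting the supports of $u_{q'}$ and $v_{q'}$.
Thus \eqref{e:parts} gives $\nu(T_qT_{q'})=0$ when $|q-q'|\ge5R$. Since
$|\mathcal Q|\le C\ell^2/R^2$, we conclude that
\begin{equation}\label{e:Tnorm}
\norm T_2\le C.
\end{equation}
Each $u_q$ vanishes on the skeleton of $\cG'$, so
$X_{u_q}^1\zeta_{\cG'}=0$. Hence
\begin{equation}\label{e:Tcoarse}
\nu(T\zeta_{\cG'})=0.
\end{equation}

To compute $\nu(T\zeta_\cG)$, fix a cell $c\subset\Lambda'$ of $\cG$ and
put $G=\log Z_c$. For $k\le3$ and real functions $p_1,\ldots,p_k$,
\begin{equation}\label{e:cellbound}
\bigl|\nu(X_{p_1}^{a_1}\cdots X_{p_k}^{a_k}G)\bigr|
\le C_r\prod_{j=1}^k\max_{z\in c}|p_j(z)|.
\end{equation}
Indeed, a derivative of $Z_c$ divided by $Z_c$ is the conditional
expectation, given $\cF_\cG$, of the same derivative of $P_c$ divided by
$P_c$. At order $j\le3$, the latter ratio is bounded by
$C(\sum_e\Xi_e)^j$ times the product of the maxima, where the sum runs
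over the edges assigned to $c$. The chain rule, H\"older's inequality, and
\eqref{e:moment} give \eqref{e:cellbound}.

Choose a point $z_c\in c$ and put $\tilde f=f-f(z_c)$. By
\eqref{e:parts}, a point $q$ contributes to $\nu(T\,X_f^3G)$ only if $u_q$
does not vanish identically on $c$. There are at most $C$ such points,
and for each of them $v_q=f-f(q)$ throughout $c$. Put
$\tilde u=u_q-u_q(z_c)$. On functions of the edges assigned to $c$,
\[
X_{u_q}^1=u_q(z_c)X^1+X_{\tilde u}^1,\qquad
X_{v_q}^2=v_q(z_c)X^2+X_{\tilde f}^2.
\]
The constant generators annihilate $G$. Thus $X_f^3G=X_{\tilde f}^3G$,
and \eqref{e:commutator} gives $X^1X_{\tilde f}^3G=-X_{\tilde f}^2G$. By
\eqref{e:global}, the term $v_q(z_c)X^2$ does not contribute to
\eqref{e:parts}. Therefore
\begin{equation}\label{e:key}
\nu(T_q\,X_f^3G)
=-u_q(z_c)\,\nu(X_{\tilde f}^2X_{\tilde f}^2G)
+\nu(X_{\tilde f}^2X_{\tilde u}^1X_{\tilde f}^3G).
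\end{equation}

We have $X_{\tilde f}^2X_{\tilde f}^2G=X_f^2X_f^2G$. Hence the first term
is $u_q(z_c)$ times the contribution of $c$ to \eqref{e:stiffness}. By
\eqref{e:cellbound}, that contribution is at most $C_r/\ell^2$ in absolute
value, and the last term of \eqref{e:key} is at most $C_r/(\ell^2R)$.
There are at most $C\ell^2$ cells in $\Lambda'$. For all but
$C\ell^2R/r'$ of them we have $\sum_qu_q(z_c)=1$. Summing \eqref{e:key}
over $q$ and $c$, we obtain
\begin{equation}\label{e:Tfine}
\bigl|\nu(T\zeta_\cG)-\norm{\zeta_\cG}_2^2\bigr|
\le C_r\Bigl(\frac1R+\frac R{r'}\Bigr)\le\frac{C_r}{\sqrt{r'}}.
\end{equation}

Finally, $\cF_{\cG'}\subset\cF_\cG$, so \eqref{e:martingale} gives
$\norm{\zeta_\cG-\zeta_{\cG'}}_2^2
=\norm{\zeta_\cG}_2^2-\norm{\zeta_{\cG'}}_2^2$.
By \eqref{e:Tnorm} and \eqref{e:Tcoarse},
$|\nu(T\zeta_\cG)|\le C\norm{\zeta_\cG-\zeta_{\cG'}}_2$. Together with
\eqref{e:Tfine}, this proves \eqref{e:scales}.
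\end{proof}

\noindent
\emph{Completion of the proof of Proposition~\ref{P:twist}.}
Given $n$, choose $r_0=1$ and then successively $r_{j+1}\ge9r_j^2$ with
$C_{r_j}/\sqrt{r_{j+1}}\le1/n$. Put $\ell=r_n$. Refine the given grid
$\cG_n$ successively to grids $\cG_j$ of mesh $r_j$. The numbers
$t_j=\norm{\zeta_{\cG_j}}_2^2$ are nonincreasing in $j$, and $t_0\le C$ by
\eqref{e:martingale} and Lemma~\ref{L:pair}. Hence $t_j-t_{j+1}\le C/n$
for some $j<n$. Lemma~\ref{L:scales} gives $t_n\le t_j\le C/\sqrt n$. For
large $n$ this is at most $\varepsilon$, which is \eqref{e:target}.
\hfill$\Box$

\medskip
The non-abelian symmetry entered through the first term of \eqref{e:key}.
The dimension entered through Lemma~\ref{L:pair} and \eqref{e:Tnorm},
whose constants do not depend on the scales.

\section{From a small cost to exponential decay}\label{S:percolation}

We now prove Proposition~\ref{P:decay}. Put $\delta=16^{-121}/2$. The
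length $\ell$ is fixed below. Since \eqref{e:decay} is trivial for
$|x-y|<\ell$, we may assume that $|x-y|\ge\ell$ and that this distance is
attained in the horizontal direction. Choose a grid of mesh $\ell$ with
vertical lines through $x$ and $y$ and a horizontal line through $x$.

The corners of the cells will be called \emph{vertices}. They form a
discrete torus with both sides at least $10$, on which we use the
sup-distance. Each vertex has eight neighbors. The point $x$ is a
vertex, and $y$ lies on a vertical side with end vertices $y'$ and $y''$.

\subsection{Interpolating rotations between vertices}

\begin{lemma}\label{L:interpolation}
For each assignment $h=(h_\alpha)$ of elements of $\Gamma$ to the
vertices, there is a gauge transformation $H_h$ with the following
properties.
\begin{enumerate}
\item[(i)] $H_h(\alpha)=h_\alpha$. On a cell, or on a side of a cell,
$H_h$ depends only on the values of $h$ at its corners, or at its ends.
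\item[(ii)] $H_{\gamma h}=\gamma H_h$ for every $\gamma\in\Gamma$.
\item[(iii)] Suppose that $h'$ and $h$ differ only at $\alpha$ and its
neighbors. Then $H_{h'}H_h^{-1}$ is a product of at most $k$ exponentials
of slow functions, for the block $\Lambda$ centered at $\alpha$. The
number $k$ depends only on $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the continuum with unit squares as cells. At the end we
compose with the piecewise affine map from $\T$, which is
$1/\ell$-Lipschitz.

The image of a Lipschitz map from a compact planar set to $\SU=S^3$ is
compact and has measure zero. It therefore avoids some point other than
$1$. Stereographic projection from that point turns the map into a
Lipschitz map to $\mathbb R^3$.

For each $\gamma\in\Gamma$ fix a Lipschitz path from $1$ to $\gamma$. On a
side directed rightward or upward from $\alpha$ to $\alpha'$, let $H_h$ be
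$h_\alpha$ times the path to $h_\alpha^{-1}h_{\alpha'}$. On the boundary
of a cell with lower left corner $\alpha$, the map $h_\alpha^{-1}H_h$ is
one of finitely many loops. Fix a Lipschitz extension of each loop to the
square, using the projection above, and multiply it by $h_\alpha$. This
gives (i) and (ii).

In (iii), the map $\Theta=H_{h'}H_h^{-1}$ is one of finitely many
Lipschitz maps, and it equals $1$ outside the interior of $\Lambda'$. In
stereographic coordinates, take the straight-line homotopy $\Theta_t$ from
$1$ to $\Theta$. For a fine subdivision of $[0,1]$, each
$\Theta_{t_{j+1}}\Theta_{t_j}^{-1}$ is uniformly close to $1$. It is
therefore the exponential of a Lipschitz function vanishing outside the
interior of $\Lambda'$. Writing $e^f=(e^{f/N})^N$ makes the Lipschitz
constants at most one.
\end{proof}

For a vertex $\alpha$, at most $|\Gamma|^{34}$ transformations
$g=H_{h'}H_h^{-1}$ arise in (iii). Let $\cB_\alpha$ be the event that
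$\mathcal R_g$ is undefined or $|\mathcal R_g-1|>\delta/3$ for one of
them. By Proposition~\ref{P:twist} and Markov's inequality, we can fix
$\ell$ so that $\mu(\cB_\alpha\,|\,\cB)\le\delta$ for every event $\cB$
allowed in that proposition. The event $\cB_\alpha$ depends only on edges
in the block $\Lambda'$ centered at $\alpha$. Successive conditioning
therefore gives
\begin{equation}\label{e:bad}
\mu\Bigl(\bigcap_{\alpha\in S}\cB_\alpha\Bigr)\le\delta^{|S|}
\end{equation}
for every set $S$ of vertices with mutual distances at least $6$.

\subsection{An auxiliary spin model}

Put $\bar P=\prod_cZ_c$, with the product over all cells. The probability
measure $\bar\mu=\bar P\,m\,dA$ agrees with $\mu$ on functions that are
invariant under the gauge transformations trivial on the skeleton. Both
$F$ and the events $\cB_\alpha$ have this invariance. Let $\mathbb P$ be
the probability measure on pairs $(A,h)$ proportional to
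\begin{equation}
\bar P(H_h\cdot A)\,m(A)\,dA,
\end{equation}
with counting measure in $h$. Since $m\,dA$ is gauge invariant,
$H_h\cdot A$ has law $\bar\mu$. Thus $\mu(F)=\mathbb E\,F(H_h\cdot A)$.

Given $A$, the spins $h$ have the law
\begin{equation}
\pi_A(h)\propto\prod_cZ_c(H_h\cdot A).
\end{equation}
By (i), this is a Markov field for the eight-neighbor adjacency. By (ii),
it is invariant under $h\mapsto\gamma h$, so $h_x$ is uniform on $\Gamma$.

The assumptions on $F$ give
$F(H_h\cdot A)=\chi(h_x)\,\Phi_A(h_{y'},h_{y''})$, where $|\Phi_A|\le1$
almost surely. Since $\sum_\gamma\chi(\gamma)=0$,
\begin{equation}\label{e:influence}
|\mu(F)|\le\mathbb E\max_{\gamma\in\Gamma}
\bigl|\pi_A(\Phi_A\,|\,h_x=\gamma)-\pi_A(\Phi_A\,|\,h_x=1)\bigr|.
\end{equation}

Call $\alpha$ \emph{good} if, for all values of its eight neighbors, the
weights $\prod_{c\ni\alpha}Z_c(H_h\cdot A)$ of the possible values of
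$h_\alpha$ are positive and within a factor $1+\delta$ of each other.
This is a property of $A$ alone.

Suppose that $H_h\cdot A\notin\cB_\alpha$. Then every change of $h$ at
$\alpha$ and its neighbors multiplies the total weight by a factor in
$[1-\delta/3,1+\delta/3]$. Since
$(1+\delta/3)/(1-\delta/3)\le1+\delta$, the vertex $\alpha$ is good. By
\eqref{e:bad}, for the same sets $S$,
\begin{equation}\label{e:notgood}
\mathbb P(\text{no vertex of $S$ is good})\le\delta^{|S|}.
\end{equation}

\subsection{The disagreement coupling}\label{S:coupling}

Fix $A$ and $\gamma\ne1$. Following \cite{vdBM}, we couple the two
conditional laws in \eqref{e:influence}. At first only $x$ is revealed.
As long as some unrevealed vertex is adjacent to a revealed vertex of
disagreement, reveal the first such vertex in a fixed order, using an
optimal coupling of its two conditional distributions. When no such
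vertex remains, the two conditional laws of the remaining spins coincide
by the Markov property, and we sample them identically.

At a good vertex, each conditional distribution is a mixture of
distributions given all the neighbors. It assigns probability at least
$(1-\delta)/|\Gamma|$ to every value. The conditional probability of
disagreement is then at most $\delta$. Put $p_\alpha=\delta$ at good
vertices and $p_\alpha=1$ at the others. The probability that all the
vertices of a given set not containing $x$ disagree is at most the
product of their $p_\alpha$.

A disagreement at $y'$ or $y''$ requires a self-avoiding path of
disagreements $x,\alpha_1,\ldots,\alpha_n$ with $n\ge|x-y|/(2\ell)$. There
are at most $8^n$ paths of length $n$. Among
$\alpha_1,\ldots,\alpha_n$ we can select a set $S$ of at least $n/121$
vertices with mutual distances at least $6$. Expanding the product and
using \eqref{e:notgood}, we obtain
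\[
\mathbb E\prod_{j=1}^np_{\alpha_j}
\le\mathbb E\prod_{\alpha\in S}
\bigl(\delta+\mathbf 1\{\alpha\text{ is not good}\}\bigr)
\le(2\delta)^{|S|}\le16^{-n}.
\]
The numbers $p_\alpha$ do not depend on $\gamma$. Hence
\eqref{e:influence} gives
\[
|\mu(F)|\le2\sum_{n\ge|x-y|/(2\ell)}8^n\,16^{-n}
\le4\cdot2^{-|x-y|/(2\ell)}.
\]
This proves Proposition~\ref{P:decay}, and with it Theorem~\ref{T:main}.
Corollary~\ref{C:RVB} follows by taking $d=1$ and using
Appendix~\ref{S:appendix}.

\section{Injective tensor-network states}\label{S:PEPS}

We prove Theorem~\ref{T:PEPS}. Here the noise can be removed separately
at each site. We may again assume that $|x-y|$, and hence $L$, is large.

Let $E$ be the set of all edges, and put
$\omega(A)=\bigotimes_e(\rho_e(A_e)\otimes1)\omega_e$. A gauge
transformation $g$ acts on this vector by rotating the four factors at
each site $z$ by $g(z)$. For an operator $M$ on these four factors, let
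$\cN_z(M)$ be the average of $\rho^*M\rho$. Here $\rho$ is the product of
the $\rho_e(A_e)$ over the edges with tail $z$, and the $A_e$ are
independent with density $w$.

The map $\cN_z$ preserves adjoints, and it commutes with rotations because
$w$ is a class function. Choose the support of $w$ so small, in terms of
$d_0$ and $\kappa_0$, that $\cN_z$ is invertible and
$\norm{\cN_z^{-1}(M)-M}\le\norm M/(2\kappa_0)$. Then
$M_z=\cN_z^{-1}(T_z^*T_z)$ is rotation invariant and satisfies
$(2\kappa_0)^{-1}\le M_z\le2$. Define
\begin{equation}\label{e:mPEPS}
m(A)=\norm\Psi^{-2}\Bigl\langle\omega(A),
\Bigl(\bigotimes_zM_z\Bigr)\omega(A)\Bigr\rangle.
\end{equation}
This function is positive and gauge invariant, and $\int Pm\,dA=1$.
Changing $A_e$ amounts to conjugating $M_{e_-}$ by a unitary, which changes
$m$ by a factor of at most $4\kappa_0$. Thus $\mu=Pm\,dA$ is admissible
with constant $4\kappa_0$.

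In \eqref{e:mPEPS}, replace $M_x$ by $\tilde O=\cN_x^{-1}(T_x^*OT_x)$ and
$M_y$ by $\tilde O'=\cN_y^{-1}(T_y^*O'T_y)$, and divide the result by
$m(A)$. Call the quotient $F(A)$. Then
\[
\mu(F)=\frac{\ip\Psi{OO'\Psi}}{\norm\Psi^2},\qquad
|F|\le(2\kappa_0)^2\norm{\tilde O}\,\norm{\tilde O'},
\]
where $\norm{\tilde O}\le2\norm O$ and $\norm{\tilde O'}\le2\norm{O'}$.
The operator $\tilde O$ is non-singlet and acts on a representation of
dimension at most $d_0^4$. There are finitely many such representations up
to equivalence. As in Section~\ref{S:twisted}, we expand $\tilde O$ in a
fixed basis of operators satisfying \eqref{e:charge}. Applying
Proposition~\ref{P:decay} to each term proves the theorem.

\section{Discussion}

We have shown that no choice of amplitudes can produce magnetic order, or
even power-law spin correlations, from nearest-neighbor singlet coverings
of a locally independent two-dimensional lattice. In particular, a spin
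liquid with algebraically decaying spin correlations cannot be a local
limit of states in $\VB_L$.

The restriction to non-singlet observables is necessary. The sum of two
columnar coverings of the square lattice has long-range correlations of
$\boldsymbol S_i\cdot\boldsymbol S_j$.

Some hypothesis beyond a bound on the bond length is also necessary.
Write $s_{ij}$ for the singlet on sites $i,j$, and consider
$s_{0,2n+1}\,s_{12}\,s_{34}\cdots s_{2n-1,2n}$ along a row of the square
lattice. The vector $s_{0j}s_{ab}$ is a linear combination of
$s_{0a}s_{bj}$ and $s_{0b}s_{aj}$. Apply this relation successively with
$(a,b)=(2n-1,2n),\ldots,(1,2)$. The result is a superposition of matchings
whose bonds have length at most three. Yet the spins at $0$ and $2n+1$ form
a perfect singlet.

Our proof gives a finite but extremely large $\xi$, and it does not give a
spectral gap for any Hamiltonian. We do not know whether the triangular
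lattice, which Anderson first considered \cite{Anderson73}, is locally
independent. A single finite cell with the property \eqref{e:LI} would
extend Theorem~\ref{T:main} to that lattice.

\appendix
\section{Verification of local independence}\label{S:appendix}

We state the results imported from \cite{Seidel,WS11}. They are statements
about the ranks of finite integer matrices, which those authors checked by
computer. We have not repeated the computations.

Let $\cC$ be a finite set of sites. A site of $\cC$ is \emph{inner} if all
its neighbors lie in $\cC$. A \emph{local covering} is a matching inside
$\cC$ that covers all inner sites. For a local covering $D$, let
$\mathcal H(D)$ be the space of vectors $s_D\otimes\phi$, where $\phi$ is an
arbitrary vector of the uncovered spins of $\cC$.

\medskip\noindent
\emph{Kagome and honeycomb lattices.}
The sum $\sum_D\mathcal H(D)$ over all local coverings is direct for the
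19-site double star of the kagome lattice \cite[Section~III]{Seidel}. It is
also direct for the honeycomb cell consisting of a hexagon and its six outer
neighbors \cite[Section~II\,B]{WS11}. Each edge $e$ lies in a copy $\cC_e$
of the respective cell. The same section of \cite{WS11} establishes this
property for ten further lattices, including the star and square-octagon
lattices.

\medskip\noindent
\emph{Square lattice.}
By \cite[Section~II\,D]{WS11}, there is a finite cell with a central inner
site that has the following property. For each of the four edges $e'$ at
the center, let $\mathcal H_{e'}=\sum_{D\ni e'}\mathcal H(D)$. Then the sum
of these four spaces is direct. For an edge $e$, let $\cC_e$ be the
translate of this cell centered at the tail of $e$.

\medskip
In each case,
\[
\Bigl(\sum_{D\ni e}\mathcal H(D)\Bigr)\cap
\Bigl(\sum_{D\not\ni e}\mathcal H(D)\Bigr)=\{0\}.
\]
Hence there is an operator $N_e$ on $\cC_e$ that is the identity on the
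first space and zero on the second. If a matching covers $\cC_e$, its edges
inside $\cC_e$ form a local covering. This gives \eqref{e:LI}.

\begin{thebibliography}{99}\small

\bibitem{AlbuquerqueAlet}
A. F. Albuquerque and F. Alet, Critical correlations for short-range
valence-bond wave functions on the square lattice, Phys. Rev. B \textbf{82},
180408 (2010).

\bibitem{AAM}
A. F. Albuquerque, F. Alet, and R. Moessner, Coexistence of long-range and
algebraic correlations for short-range valence-bond wave functions in three
dimensions, Phys. Rev. Lett. \textbf{109}, 147204 (2012).

\bibitem{Anderson73}
P. W. Anderson, Resonating valence bonds: A new kind of insulator?, Mater.
Res. Bull. \textbf{8}, 153 (1973).

\bibitem{Anderson87}
P. W. Anderson, The resonating valence bond state in La$_2$CuO$_4$ and
superconductivity, Science \textbf{235}, 1196 (1987).

\bibitem{vdBM}
J. van den Berg and C. Maes, Disagreement percolation in the study of Markov
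fields, Ann. Probab. \textbf{22}, 749 (1994).

\bibitem{CanoFendley}
J. Cano and P. Fendley, Spin Hamiltonians with resonating-valence-bond ground
states, Phys. Rev. Lett. \textbf{105}, 067205 (2010).

\bibitem{CCK}
J. T. Chayes, L. Chayes, and S. A. Kivelson, Valence bond ground states in a
frustrated two-dimensional spin-1/2 Heisenberg antiferromagnet, Commun. Math.
Phys. \textbf{123}, 53 (1989).

\bibitem{DHY}
J. Ding, F. Huang, and P. Yang, Exponential decay for the two-dimensional
Heisenberg model, arXiv:2611.04908.

\bibitem{KRS}
S. A. Kivelson, D. S. Rokhsar, and J. P. Sethna, Topology of the resonating
valence-bond state: Solitons and high-$T_c$ superconductivity, Phys. Rev. B
\textbf{35}, 8865 (1987).

\bibitem{KohmotoShapir}
M. Kohmoto and Y. Shapir, Antiferromagnetic correlations of the
resonating-valence-bond state, Phys. Rev. B \textbf{37}, 9439 (1988).

\bibitem{Li}
R. Li, A short proof of exponential decay in two-dimensional $O(N)$ models,
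arXiv:2612.44513.

\bibitem{LDA}
S. Liang, B. Dou\c{c}ot, and P. W. Anderson, Some new variational
resonating-valence-bond-type wave functions for the spin-1/2 antiferromagnetic
Heisenberg model on a square lattice, Phys. Rev. Lett. \textbf{61}, 365 (1988).

\bibitem{NLSM}
NLSM community, Exponential spin decay in the planar $O(n)$ model, notes,
December 2026, as cited in \cite{Li}.

\bibitem{OpenAI}
OpenAI, Exponential decay in two-dimensional classical $O(n)$ models,
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Oshikawa}
M. Oshikawa, Faster-than-power-law decay of order parameter correlations in
the two-dimensional RP$^2$ model: a rigorous result by vibe-proving,
arXiv:2610.41256.

\bibitem{Pei}
Y. R. Pei, The massive phase of the two-dimensional Heisenberg model is stable
under small anisotropy, arXiv:2611.01532.

\bibitem{Polyakov}
A. M. Polyakov, Interaction of Goldstone particles in two dimensions.
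Applications to ferromagnets and massive Yang--Mills fields, Phys. Lett. B
\textbf{59}, 79 (1975).

\bibitem{RK}
D. S. Rokhsar and S. A. Kivelson, Superconductivity and the quantum hard-core
dimer gas, Phys. Rev. Lett. \textbf{61}, 2376 (1988).

\bibitem{Seidel}
A. Seidel, Linear independence of nearest-neighbor valence-bond states on the
kagome lattice and construction of SU(2)-invariant spin-1/2 Hamiltonian with a
Sutherland--Rokhsar--Kivelson quantum liquid ground state, Phys. Rev. B
\textbf{80}, 165131 (2009); arXiv:0906.0357.

\bibitem{Sutherland}
B. Sutherland, Systems with resonating-valence-bond ground states:
Correlations and excitations, Phys. Rev. B \textbf{37}, 3786 (1988).

\bibitem{TSH}
Y. Tang, A. W. Sandvik, and C. L. Henley, Properties of
resonating-valence-bond spin liquids and critical dimer models, Phys. Rev. B
\textbf{84}, 174427 (2011).

\bibitem{WS11}
J. Wildeboer and A. Seidel, Linear independence of nearest-neighbor valence
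bond states in several two-dimensional lattices, Phys. Rev. B \textbf{83},
184430 (2011); arXiv:1101.1621.

\bibitem{WS12}
J. Wildeboer and A. Seidel, Correlation functions in SU(2)-invariant RVB spin
liquids on nonbipartite lattices, Phys. Rev. Lett. \textbf{109}, 147208 (2012).

\bibitem{YangYao}
F. Yang and H. Yao, Frustrated resonating valence bond states in two
dimensions: Classification and short-range correlations, Phys. Rev. Lett.
\textbf{109}, 147209 (2012).

\end{thebibliography}
\end{document}
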